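\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\half}{\frac{1}{2}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{prop}{Proposition}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]

\begin{document}

\title[Yang-Mills with discontinuous data]{\bf Global well-posedness for the Yang-Mills system with large discontinuous data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Yang-Mills system in three space dimensions is shown to be globally well-posed for arbitrarily large data which are finite sums of waves, each of bounded variation in one direction and regular in the orthogonal ones. The curvature is only a measure and the energy may be locally infinite. The potential need not lie in the scaling critical space $H^{1/2}_{loc}$, nor in any critical Fourier-Lebesgue space $\widehat H^{3/r-1,r}$, $1<r\le 2$. In particular, any finite number of plane-fronted impulsive waves, of any strength and in any directions, pass through each other and define a unique global solution. The conservation of energy is replaced by an estimate for the curvature minus the parallel transport of its singular part.
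\end{abstract}
\maketitle
\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\hspace{-1.5em}{\it 2020 Mathematics Subject Classification:} 35Q40, 35L70, 35L67}

\section{Introduction}

\noindent
Let $\mathcal G$ be a compact group of unitary matrices, for instance $SO(n)$ or $SU(n)$, and let $\g$ be its Lie algebra, equipped with an invariant inner product. A potential $A_\alpha:\R^{1+3}\to\g$ has the covariant derivative $D_\alpha=\partial_\alpha+[A_\alpha,\cdot\,]$ and the curvature
$$F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta]\,.$$
We consider the Yang-Mills system
\begin{equation}\label{YM}
D^\alpha F_{\alpha\beta}=0
\end{equation}
for the metric $diag(-1,1,1,1)$, with $x^0=t$. The equation for $\beta=0$ is the Gauss law, a constraint on the data. Smooth decaying solutions conserve the energy $\|F(t)\|_{L^2}^2$. The scaling $A\mapsto\lambda A(\lambda t,\lambda x)$ singles out the exponent $s=\frac3r-1$ for the Fourier-Lebesgue norms
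$$\|A\|_{\widehat H^{s,r}}=\|\langle\xi\rangle^s\widehat A\|_{L^{r'}}\,,$$
and thus $s=\half$ for Sobolev spaces. We use the invariance under $A_\alpha\mapsto UA_\alpha U^{-1}-(\partial_\alpha U)U^{-1}$ to impose the temporal gauge $A_0=0$.

Global existence for large smooth data is due to Eardley and Moncrief \cite{EM}, and for data of finite energy to Klainerman and Machedon \cite{KM}, cf. also Selberg-Tesfahun \cite{ST} and Oh \cite{O}. Below the energy norm Tao \cite{Ta} proved local well-posedness for small data in $H^s$, $s>\frac34$. Local results in Lorenz gauge were obtained by Tesfahun \cite{Te} and Pecher \cite{P1}. In \cite{P}, which is our starting point, Pecher showed local well-posedness in $\widehat H^{s,r}$ for $s>\frac{16}{7r}-\frac27$, $1<r\le2$, and so came arbitrarily close to scaling as $r\to1$. For large data and all times the lowest regularity in the literature known to us is $H^s$, $s>\frac56$, due to Gavrus \cite{Ga}.

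No theory in these spaces at or above the scaling exponent can contain the simplest singular solutions, the impulsive waves. For these $A$ jumps across a null plane and $F$ contains a Dirac measure. A localized jump belongs to $\widehat H^{s,r}$ only for $s<\frac1r$. It therefore just misses the critical space for $r=2$, and misses it by a full derivative as $r\to1$. Collisions of such waves, with sources on the fronts, are the classical model for high energy collisions of nuclei \cite{KMW}. In general relativity the corresponding problem goes back to Khan and Penrose \cite{KP}. Luk and Rodnianski \cite{LR1}, \cite{LR2} solved it locally for one and two waves, and Luk and Van de Moortel \cite{LV} for three small waves under a symmetry assumption. For general semilinear systems there is a local theory of bounded discontinuous solutions \cite{M}, and three waves are known to create new singularities \cite{RR}.

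We prove that (\ref{YM}) is globally well-posed in a class which contains any finite number of plane-fronted impulsive waves, and more generally waves with arbitrary profiles of bounded variation. There is no assumption of smallness, symmetry or decay, and the waves may overlap initially. To our knowledge this is the first global well-posedness result for large Yang-Mills fields without symmetry which lie outside the critical Sobolev space. The gain comes from the structure of the data: the fronts are flat, have finitely many directions, and the amplitudes are regular along them. We do not treat general data in $H^s$.

The proof has three ingredients. First, the curvature solves a linear Weyl equation in the background $A$. We subtract from it the parallel transport of its singular part along light rays. The error only meets those components of the remainder $H$ which are controlled by the energy flux. Secondly, a light ray which crosses a wave picks up a bounded amount of the relevant curvature component, whatever the thickness of the wave and the angle of crossing. These two facts give a linear inequality for the energy of $H$. Thirdly, Kirchhoff's formula bounds $H$ pointwise, but only by the square of the integrals of the curvature along light rays. We close this superlinear estimate by integrating Kirchhoff's formula along a ray. Then both factors of the nonlinearity are controlled by the flux, and only a logarithm is lost.

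Energy estimates which avoid the singular curvature components were introduced in \cite{LR1}, with a different renormalization. The use of the flux in Kirchhoff's formula is the method of \cite{EM}, in the covariant form of Klainerman-Rodnianski \cite{KR}. The logarithmic Gronwall arguments are of the type used by Brezis-Gallouet \cite{BG} and Yudovich \cite{Y}.

Section 2 contains the main results. In Section 3 we collect the energy inequality and some integrals over light cones. Section 4 describes the null structure. The a priori estimates are proved in Section 5, and existence and uniqueness in Section 6.

\section{Main results}

Put $E_k=F_{0k}=\partial_tA_k$ and $B_k=\half\epsilon_{klm}F_{lm}$. Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices and
$$\Psi=\sigma\cdot(B+iE)\in M_2(\mathbb C)\otimes\g\,.$$
Every trace-free element $\Phi$ of this space has such a form, and we write $E(\Phi)$ for its electric part. The system (\ref{YM}) and the Bianchi identity together are equivalent to
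\begin{equation}\label{Weyl}
\D\Psi:=(D_t+\sigma_kD_k)\Psi=0\,.
\end{equation}
For $\omega\in S^2$ we set
$$\Pi^\omega_\pm=\tfrac12(1\pm\sigma\cdot\omega)\,,\quad u_\omega=x\cdot\omega-t\,,\quad L_\omega=\partial_t+\omega\cdot\nabla\,,\quad \alpha_\omega(\Phi)=\Pi_-^\omega\Phi\,\Pi_+^\omega\,.$$
We call $\Phi$ {\em $\omega$-polarized} if $\Phi=\Pi^\omega_+\Phi\,\Pi^\omega_-$. This is the algebraic form of a plane wave moving in the direction $\omega$. Such a $\Phi$ is trace-free, and $E(\Phi)\perp\omega$.

We prescribe $A(0)=a$, $\partial_tA(0)=e$, subject to the Gauss law
\begin{equation}\label{Gauss}
\dv e+[a_k,e_k]=0\,.
\end{equation}
Fix distinct unit vectors $\omega_1,\dots,\omega_n$ and a locally finite positive measure $\mu$ on $\R$. By enlarging both we may assume that the set of directions is invariant under $\omega\mapsto-\omega$, and that $\mu$ is even and dominates Lebesgue measure. An index $j$ will stand for $\omega_j$. In connection with this index we write $x=u\omega_j+y$, $y\perp\omega_j$, and $\mu_j=\mu(du)\,dy$. Let $\mathcal M_j$ be the space of measures $f(u,y)\,\mu_j$ such that $\partial_y^\beta f$ is locally bounded for $|\beta|\le2$.

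\begin{Def}\label{Def1}
The data $a=\sum_{j=1}^na^{(j)}$, $e=\sum_{j=0}^ne^{(j)}$ are called admissible if they satisfy (\ref{Gauss}) and
\begin{enumerate}
\item[(i)] $\partial_y^\beta a^{(j)}\in L^\infty_{loc}$ for $|\beta|\le2$, and $\partial_ua^{(j)}\in\mathcal M_j$,
\item[(ii)] $e^{(j)}\in\mathcal M_j$ and $e^{(j)}\perp\omega_j$ for $j\ge1$,
\item[(iii)] $|e^{(0)}|\le C$ and $|\nabla e^{(0)}|\le C\sum_j\mu_j$ on each compact set.
\end{enumerate}
\end{Def}

At a jump we always give a function the mean of its one-sided limits, as in Vol'pert's calculus \cite{V}. This defines the product in (\ref{Gauss}). We shall see after Lemma \ref{approx} that $a^{(j)}$ and $e^{(j)}$, $j\ge1$, can be chosen freely.

If $f\perp\omega$, then $\sigma\cdot f$ is the sum of an $\omega$-polarized and a $(-\omega)$-polarized term. We apply this to $f=\omega_j\times\partial_ua^{(j)}+ie^{(j)}$ and obtain for the initial curvature
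\begin{equation}\label{split}
\Psi^0=H^0+\sum_jG_j^0\,,\qquad G_j^0=g_j^0(u,y)\,\mu_j\in\mathcal M_j\,.
\end{equation}
Here $G_j^0$ is $\omega_j$-polarized. The locally bounded function $H^0$ consists of $e^{(0)}$, the terms $\partial_ya^{(j)}$ and the commutators $[a_k,a_l]$.

To define solutions we extend all fields by zero to $t<0$. Suppose that $A$ is locally bounded and that $A(\cdot,x)$ has locally bounded variation for almost every $x$. By our convention $A$ then has a restriction to every null plane $N_{j,c}=\{u_j=c\}$, which we parametrize by $x$. Let $W_j(c,\cdot)$ be the parallel transport along its generators,
$$\omega_j\cdot\nabla W_j+(\omega_j\cdot A)W_j=0\,,\qquad W_j=1\ \text{ for } t\le 0\,,$$
and define for $t>0$
\begin{equation}\label{G}
g_j(c,x)=W_j\,g_j^0(c,y)\,W_j^{-1}\,,\qquad G_j=\int g_j(c,x)\,\delta(u_j-c)\,d\mu(c)\,.
\end{equation}
For $T>0$ let $K_t=\{(t',x):0\le t'<t,\ |x|<T-t'\}$ and $K=K_T$.

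\begin{Def}\label{Def2}
Such a potential $A$, with $A_0=0$ and $A(0+,\cdot)=a$, is a solution with data $(a,e)$ if the following conditions hold.
\begin{enumerate}
\item[(i)] Its curvature in $t>0$ is $\Psi=H+\sum_jG_j$ with $H\in L^2_{loc}(\R^{1+3})$.
\item[(ii)] $\D\Psi=\delta(t)\Psi^0$ in the sense of distributions.
\item[(iii)] For every $T$ there is a constant $C$ such that
\begin{equation}\label{class}
\int_{|x|<T}\exp\Big(\frac1C\int_0^{T-|x|}|H|^2dt\Big)dx\le C\,,\qquad \int_{l\cap K}|\alpha_j(H)|\,dt\le C
\end{equation}
for all $j$ and almost every line $l$ with direction $L_j$.
\end{enumerate}
\end{Def}

Our main result is the following. Negative times are covered by time reversal.

\begin{theorem}\label{Theorem1}
For all admissible data there is exactly one solution on $[0,\infty)\times\R^3$. It is the limit in $L^p_{loc}$, $p<\infty$, of smooth solutions of (\ref{YM}).

It depends continuously on the data in the following sense. Given $T$ and two admissible data sets, assume that
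$$d:=\|a-a'\|_{L^\infty}+\|H^0-H'^0\|_{L^2}+\sum_j\int\|(g_j^0-g_j'^0)(c,\cdot)\|_{H^1_y}\,d\mu(c)\le1\,,$$
where the norms are taken in $|x|<T$. Then
$$\|A-A'\|_{L^\infty_tL^2_x(K)}+\|H-H'\|_{L^\infty_tL^2_x(K)}\le Cd^{\,\theta}\,.$$
The constants $C$ and $\theta>0$ depend only on $T$, $\g$, $\mu$, the directions and the local bounds in Definition \ref{Def1}.
\end{theorem}

By (\ref{G}), $|g_j|$ is constant along light rays. Thus each wave survives every collision with its strength unchanged. It is only rotated in $\g$, and everything else which the collisions produce is locally square integrable.

\begin{Cor}\label{Cor1}
Let $\nu_1,\dots,\nu_k$ be any unit vectors, $\phi_i\in BV_{loc}(\R)$ and $b_i\in C^3(\R^3,\g^3)$. The data
$$a(x)=\sum_{i=1}^k\phi_i(x\cdot\nu_i)\,b_i(x)\,,\qquad e=0$$
have a unique global solution. The smooth solutions with radially mollified data converge to it.
\end{Cor}

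\begin{proof}
The data are admissible for the directions $\pm\nu_i$ and any $\mu$ as above which dominates the measures $|\phi_i'|$. For $e=0$ the approximations in Section 6 are the mollified data.
\end{proof}

The estimate which replaces the conservation of energy needs less regularity. It is uniform in the number, the directions and the thickness of the waves. We write $D_\perp$ for the covariant derivatives in the spatial directions orthogonal to the relevant $\omega$.

\begin{theorem}\label{Theorem2}
Let $A$ be a smooth solution of (\ref{YM}). Let $G_j$ be finitely many smooth $\omega_j$-polarized fields with $D_{L_j}G_j=0$, and $H=\Psi-\sum_jG_j$. Put
$$M=\sum_j\int\big(\|G_j(0)\|_{L^\infty_y}+\|G_j(0)\|_{L^2_y}+\|D_\perp G_j(0)\|_{L^2_y}\big)\,du\,,$$
with norms taken in $|x|<T$. Then, with $C$ depending only on $\g$,
$$\|H(t)\|_{L^2(|x|<T-t)}\le C\big(\|H(0)\|_{L^2(|x|<T)}+t^{\half}M(1+M)\big)\,e^{CM^2t^2}\,.$$
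The same bound holds for the flux norm $\E[H](t)$ defined below.
\end{theorem}

We fix some more notation. $\Box_A=D_t^2-D_kD_k$ is the covariant wave operator. Brackets of matrix-valued fields are defined by $[X\otimes\xi,Y\otimes\eta]=XY\otimes[\xi,\eta]$, and $|\cdot|$ is the Hilbert-Schmidt norm. Null planes and backward light cones are graphs over $x$, and we integrate over them with respect to $dx$. We let $\E[\Phi](t)$ be the supremum of
$$\|\Phi(t')\|_{L^2(|x|<T-t')}\quad(0\le t'<t)\qquad\text{and}\qquad\|\Pi^\nu_-\Phi\|_{L^2(N\cap K_t)}\,,$$
where $N$ is any null plane or backward light cone, and $L_\nu$ is its generator at the given point. Finally $\sum_k'$ denotes, for given $j$, the sum over all $k$ with $\omega_k\ne\pm\omega_j$.

\section{Preliminaries}

We use the following theorem of Eardley-Moncrief \cite{EM}, in the version without decay assumptions due to Chru\'sciel-Shatah \cite{CS}.

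\begin{prop}\label{smooth}
If $a,e\in C^\infty(\R^3)$ satisfy (\ref{Gauss}), then (\ref{YM}) has a smooth solution on $\R^{1+3}$ in temporal gauge with these data.
\end{prop}

The energy inequality tolerates sources concentrated on null planes, provided they have the right algebraic form.

\begin{lemma}\label{energy}
Let $A$ and $\Phi$ be smooth and $\D\Phi=f+\sum_js_j$, where $s_j=\Pi^j_-s_j$. Then
\begin{equation}\label{en}
\E[\Phi](t)\le\|\Phi(0)\|_{L^2(|x|<T)}+2\|f\|_{L^1_tL^2_x(K_t)}+2\sum_j\int\|s_j\|_{L^2(N_{j,c}\cap K_t)}\,dc\,.
\end{equation}
For $A=0$ this extends to distributional solutions $\Phi\in L^2_{loc}$ with sources $\int s_j(c,x)\delta(u_j-c)\,d\mu(c)$. In that case $dc$ is replaced by $d\mu(c)$, and $\E$ is the essential supremum over the time slices and the planes $N_{j,c}$.
\end{lemma}

\begin{proof}
We have $\partial_t|\Phi|^2+\partial_k\langle\Phi,\sigma_k\Phi\rangle=2\,{\rm Re}\langle\Phi,\D\Phi\rangle$. The flux density through a graph $t=\tau(x)$ is $\langle\Phi,(1-\sigma\cdot\nabla\tau)\Phi\rangle$. It is nonnegative if $|\nabla\tau|\le1$, and equals $2|\Pi_-^\nu\Phi|^2$ if $\nabla\tau=\nu\in S^2$. Integration over the part of $K_t$ below such a graph gives
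$$\E[\Phi](t)^2\le\|\Phi(0)\|_{L^2}^2+2\int_{K_t}|\langle\Phi,\D\Phi\rangle|\,.$$
Since $\langle\Phi,s_j\rangle=\langle\Pi^j_-\Phi,s_j\rangle$, (\ref{en}) follows from the Cauchy-Schwarz inequality on time slices and on the planes $N_{j,c}$. For the last statement we extend $\Phi$ by zero to $t<0$ and convolve with a mollifier supported in the forward light cone.
\end{proof}

We write the points of the backward cone with vertex $p=(t_0,x_0)\in K$ as $q=p-r(1,\nu)$, where $0<r<t_0$, $\nu\in S^2$, and put $d\Sigma=r\,dr\,d\nu$. For $\omega\in S^2$ let
$$v=u_\omega(q)-u_\omega(p)=r(1-\nu\cdot\omega)\,,$$
and let $z$ be the component of $-r\nu$ orthogonal to $\omega$. A change of variables shows
\begin{equation}\label{cone}
d\Sigma=v^{-1}dv\,dz\,,\qquad 0\le v\le2T\,,\qquad|z|^2\le2Tv\,.
\end{equation}

\begin{lemma}\label{cones}
Let $0\le m\in L^1(\R)$ and $\omega\ne\omega'$. Then
\begin{equation}\label{c1}
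r\int_{S^2}m(u_\omega(q))\,d\nu\le2\pi\|m\|_{L^1}\,,\qquad\int m(u_\omega)\,m(u_{\omega'})\,d\Sigma\le\frac{2\pi\|m\|_{L^1}^2}{1-\omega\cdot\omega'}\,.
\end{equation}
Let the vertex run through a null segment $p(s)=(s,x_*+s\omega)$ in $K_t$. Then $v$ and $z$ are functions of $q$ alone, and for $f\ge0$
\begin{equation}\label{c2}
\int\Big(\int f\,d\Sigma\Big)ds\le\sum_U\frac2U\int_{P_U}f\,dt\,dx\,.
\end{equation}
Here $U$ runs through $2T,T,T/2,\dots$, and $P_U=K_t\cap\{U/2<v\le U,\ |z|^2\le2TU\}$.
\end{lemma}

\begin{proof}
The first bound follows by using $\nu\cdot\omega$ as a variable. If $\omega'=-\omega$, the image of $d\Sigma$ on the complete cone under $(v,v')$ is $\pi\,dv\,dv'$ on a quadrant. In general a Lorentz transformation maps $L_\omega,L_{\omega'}$ to $(\frac{1-\omega\cdot\omega'}2)^{1/2}L_{\pm\omega}$ and preserves $d\Sigma$. This gives the second bound.

The map $(s,r,\nu)\mapsto q$ is injective for $v>0$, because the condition that $p(s)-q$ be null is then a nontrivial linear equation for $s$. Its Jacobian is given by $dt\,dx=v\,d\Sigma\,ds$. Together with (\ref{cone}) this proves (\ref{c2}).
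\end{proof}

For $0<\beta<1$ put $I_\beta m=|\cdot|^{-\beta}*m$. By Minkowski's inequality,
\begin{equation}\label{w1}
\|I_{1/2}m\|_{L^{2,\infty}(\R)}+\|I_{1/3}m\|_{L^{5/2}(-T,T)}\le C_T\|m\|_{L^1}\,.
\end{equation}
Integration of the distribution function gives
\begin{equation}\label{w2}
\int_0^T\min(R,|f|)^2\,dt\le T+2\|f\|_{L^{2,\infty}}^2\log R\qquad(R\ge1)\,.
\end{equation}
We also need that for all real $b,c$ and all $\lambda>0$
\begin{equation}\label{w3}
\int_0^\infty e^{-\lambda r}|c+br|^{-\beta}dr\le C_\beta\,\lambda^{-1}|c|^{-\beta}\,.
\end{equation}
This is clear on the set where $|c+br|\ge|c|/2$. On its complement we have $r\ge r_0/2$ with $r_0=|c/b|$, and the integral is at most $Cr_0e^{-\lambda r_0/2}|c|^{-\beta}$.

\section{Reformulation of the problem and null structure}

In this section $A$ is a smooth solution of (\ref{YM}). Applying $D_t-\sigma_kD_k$ to (\ref{Weyl}) we obtain
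\begin{equation}\label{wave}
\Box_A\Psi=i[\Psi,\Psi]\,.
\end{equation}

\begin{lemma}\label{null}
Let $\Phi,\Phi'$ be trace-free, $\omega\in S^2$, $\Pi_\pm=\Pi_\pm^\omega$ and $L=L_\omega$. Then
\begin{align}
\label{n1}
|[\Phi,\Phi']|&\le C\big(|\Pi_-\Phi|\,|\Phi'|+|\Phi|\,|\Pi_-\Phi'|\big)\,,\\
\label{n2}
|\alpha_\omega([\Phi,\Phi'])|&\le C\,|\Pi_-\Phi|\,|\Pi_-\Phi'|\,.
\end{align}
For unit vectors $\xi\perp\omega$ the component $F_{L\xi}$ is a linear function of $\alpha_\omega(\Psi)$. If $G$ is $\omega_j$-polarized and $\kappa=1-\omega\cdot\omega_j$, then $[G,G]=0$ and
\begin{gather}
\label{n3}
|\Pi_-G|\le\kappa^{\half}|G|\,,\qquad|\alpha_\omega(G)|\le\kappa|G|\,,\\
\label{n4}
|\alpha_\omega([G,\Phi])|+|\alpha_\omega([\Phi,G])|\le C\kappa^{\half}|G|\,|\Pi^j_-\Phi|\,.
\end{gather}
If moreover $|G|\le m(u_j)$ on a segment $l$ with direction $L$, then
\begin{equation}\label{cross}
\int_l|\alpha_\omega(G)|\,dt\le\|m\|_{L^1}\,.
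\end{equation}
\end{lemma}

\begin{proof}
Since $\Phi$ is trace-free, its diagonal blocks $\Pi_\pm\Phi\Pi_\pm$ have equal norms. Hence $|\Phi\Pi_+|=|\Pi_-\Phi|$, and this quantity controls all blocks except $\Pi_+\Phi\Pi_-$. The bracket of two blocks of the last type vanishes. This gives (\ref{n1}) and $[G,G]=0$. The bound (\ref{n2}) follows from $\alpha_\omega([\Phi,\Phi'])=[\Pi_-\Phi,\Phi'\Pi_+]$. For $\omega=(0,0,1)$ the only entry of $\alpha_\omega(\Psi)$ is
$$B_1-E_2+i(E_1+B_2)=-F_{L2}+iF_{L1}\,.$$
The matrices $\Pi_-\Pi^j_+$ and $\Pi^j_-\Pi_+$ have operator norm $(\kappa/2)^{1/2}$. This implies (\ref{n3}). It also implies (\ref{n4}), because the two terms there are $[\Pi_-G,\Pi^j_-\Phi\Pi_+]$ and $[\Pi_-\Phi\Pi^j_+,G\Pi_+]$. Finally $Lu_j=-\kappa$, so (\ref{cross}) follows from (\ref{n3}).
\end{proof}

The estimate (\ref{cross}) is decisive. A ray which crosses a wave at a small angle stays in it for a long time, but the polarization compensates this exactly.

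\begin{lemma}\label{transport}
Let $G$ be $\omega$-polarized and $D_LG=0$, where $L=L_\omega$. With summation over an orthonormal basis $\xi$ of $\omega^\perp$ we have
\begin{align}
\label{t1}
\D G&=(\sigma\cdot\xi)D_\xi G=\Pi_-^\omega\D G\,,& D_LD_\xi G&=[F_{L\xi},G]\,,\\
\label{t2}
\Box_AG&=-D_\xi D_\xi G-[\omega\cdot E,G]\,,& D_L\Box_AG&=-2[F_{L\xi},D_\xi G]\,.
\end{align}
\end{lemma}

\begin{proof}
We have $(\sigma\cdot\omega)G=G$, and $\sigma\cdot\xi$ anticommutes with $\sigma\cdot\omega$. This gives the first identity. The second and third follow from $[D_\alpha,D_\beta]=[F_{\alpha\beta},\cdot\,]$. For the last one apply $D^\beta$ to $D_LD_\beta G=[F_{L\beta},G]$ and use (\ref{YM}). The result is $D_LD^\beta D_\beta G=2[F_{L\beta},D^\beta G]$. Both one-forms on the right vanish on the null vector $L$, so only their components in the directions $\xi$ contribute.
\end{proof}

The next lemma is essentially contained in \cite{EM} and \cite{KR}. We give the proof, because we need the precise form of the data term.

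\begin{lemma}\label{KS}
Let $p=(t_0,x_0)$ and $\gamma(r,\nu)=\int_0^r\rho\,|\alpha_\nu(\Psi)(p-\rho(1,\nu))|\,d\rho$. For every smooth $\Phi$
\begin{equation}\label{K}
\begin{split}
|\Phi(p)|\le{}& C\int_{S^2}\big(|\Phi|+t_0|D_{t,x}\Phi|\big)(0,x_0-t_0\nu)\,d\nu\\
&+C\int\Big(|\Box_A\Phi|+\frac{\gamma^2}{r^2}|\Phi|\Big)\,d\Sigma\,.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is $\g$-valued. Extend a unit vector $w(p)\in\g$ by parallel transport along all straight lines through $p$. Then $Sw=0$ for $S=(q-p)^\alpha D_\alpha$. Commuting derivatives and using (\ref{YM}) we find
$$(S+1)D_\beta w=(q-p)^\alpha[F_{\alpha\beta},w]\,,\qquad(S+2)\Box_Aw=-2(q-p)^\alpha[F_{\alpha\beta},D^\beta w]\,.$$
On the cone, $S$ is $r$ times the covariant derivative along the generator, and again only directions $\xi\perp\nu$ contribute to the last contraction. Integration gives $|D_\xi w|\le C\gamma/r$, and then
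$$r^2|\Box_Aw|\le C\int_0^r\gamma\,\partial_\rho\gamma\,d\rho\le C\gamma^2\,.$$
The scalar function $\varphi=\langle w,\Phi\rangle$ satisfies
$$\Box\varphi=\langle w,\Box_A\Phi\rangle-\langle\Box_Aw,\Phi\rangle-2\partial_\alpha Z^\alpha\,,\qquad Z^\alpha=\langle D^\alpha w,\Phi\rangle\,.$$
We insert this into Kirchhoff's formula
$$4\pi\varphi(p)=\int_{S^2}\big(\varphi+t_0(\partial_t-\nu\cdot\nabla)\varphi\big)(0,x_0-t_0\nu)\,d\nu+\int\Box\varphi\,d\Sigma\,.$$
Away from $p$, the measure $d\Sigma$ is a multiple of $\delta(Q)$ with $Q=(q-p)^\alpha(q-p)_\alpha$, and $Z^\alpha\partial_\alpha Q=0$. So the integral of $-2\partial_\alpha Z^\alpha$ reduces to the boundary term $-2t_0\int\langle D_tw,\Phi\rangle\,d\nu$ at $t=0$. (A cutoff at distance $\epsilon$ from the vertex contributes $O(\epsilon)$.) On the cone $(D_t-\nu\cdot D)w=2D_tw$. Hence this boundary term cancels the part of the data term in which $w$ is differentiated, and (\ref{K}) follows.
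\end{proof}

\section{A priori estimates}

\begin{proof}[Proof of Theorem \ref{Theorem2}]
Write $\E=\E[H]$. We have $\D H=-\sum_j\D G_j$. By (\ref{t1}) and Lemma \ref{energy},
$$\E(t)\le\|H(0)\|_{L^2}+C\sum_j\int\|D_\perp G_j\|_{L^2(N_{j,c}\cap K_t)}\,dc\,.$$
Along a generator of $N_{j,c}$ the norm $|G_j|$ is constant. Thus (\ref{t1}) and (\ref{cross}) give on this generator
$$|D_\perp G_j(s)|\le|D_\perp G_j(0)|+C|G_j(0)|\Big(M+\int_0^s|\alpha_j(H)|\,dt\Big)\,.$$
The $L^2_y$-norm of the last integral is at most $s^{1/2}\E(s)$. We take the $L^2$-norm in $(s,y)$, integrate over $c$ and sum over $j$. This yields
$$\E(t)\le\|H(0)\|_{L^2}+Ct^{\half}M(1+M)+CM\Big(\int_0^ts\,\E(s)^2ds\Big)^{\half}\,.$$
Gronwall's lemma for $\E^2$ completes the proof.
\end{proof}

We come to the pointwise estimates. The function $m$ below describes the profiles of the waves, and only its $L^1$-norm enters.

\begin{prop}\label{main}
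Let $A,G_j,H$ be as in Theorem \ref{Theorem2}, with $A_0=0$ and distinct directions. Let $m\ge1$ be a bounded Borel function on $[-T,T]$, extended by zero, and put $m_j=m(u_j)$. Assume that $\|m\|_{L^1}\le\Lambda$ and that for $t=0$, $|x|<T$,
\begin{equation}\label{hyp}
\begin{gathered}
|A|+|H|\le\Lambda\,,\qquad|D_xH|\le\Lambda\sum_jm_j\,,\\
|G_j|+|D_\perp G_j|\le\Lambda m_j\,,\qquad|\Box_AG_j|\le\Lambda m_j\Big(1+{\sum_k}'m_k\Big)\,.
\end{gathered}
\end{equation}
Then $|A|\le C$ on $K$ and (\ref{class}) holds, where $C$ depends only on $T$, $\Lambda$, $\g$ and the directions.
\end{prop}

\begin{proof}
All constants have this dependence. By Theorem \ref{Theorem2} we have $\E[H](T)\le C$. For a vertex $p\in K$, (\ref{cross}) and the Cauchy-Schwarz inequality give
$$\gamma^*(\nu):=\sup_r\frac{\gamma(r,\nu)^2}r\le C+2\int_0^{t_0}|\Pi^\nu_-H|^2r^2dr\,.$$
The flux through the cone is bounded, so
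\begin{equation}\label{gam}
\int_{S^2}\gamma^*\,d\nu\le C\,,\qquad\int\frac{\gamma^2}{r^2}|\Phi|\,d\Sigma\le C\sup_\nu\int_0^{t_0}|\Phi(p-r(1,\nu))|\,dr\,.
\end{equation}

\noindent{\bf Step 1: Waves which overlap initially.}
Let $S_j$ be the parallel transport of $\Box_AG_j|_{t=0}$ along $L_j$, and let $R_j$ solve $\Box_AR_j=S_j$ with zero data. Both fields are $\omega_j$-polarized. With $u_{jk}=(x-t\omega_j)\cdot\omega_k$ we have $|S_j|\le\Lambda m_j(1+\sum_k'm(u_{jk}))$. We claim that on $K$
\begin{equation}\label{R}
|R_j|\le C\min(w_j,w_j')\,,
\end{equation}
where
$$w_j=(I_{1/2}m)(u_j)\,,\qquad w_j'=1+{\sum_k}'(I_{1/3}m)(u_j)\,(I_{1/3}m)(u_{jk})\,.$$
Both weights are bounded below, since $m\ge1$.

Use (\ref{cone}) with $\omega=\omega_j$. For fixed $v$ the variable $z$ lies in a disc of radius $Cv^{1/2}$. On this disc $u_{jk}$ is an affine function with a fixed nonzero gradient, and $|u_{jk}(q)-u_{jk}(p)|\le Cv^{1/2}$. Hence
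$$\int m_j\,m(u_{jk})\,d\Sigma\le C\iint_{|v'|\le Cv^{1/2}}m(u_j(p)+v)\,m(u_{jk}(p)+v')\,v^{-\half}\,dv\,dv'\,.$$
In this region $v^{-1/2}\le Cv^{-1/3}|v'|^{-1/3}$. Together with (\ref{c1}) we obtain $\int|S_j|\,d\Sigma\le Cw(p)$, both for $w=w_j$ and for $w=w_j'$. Moreover both weights satisfy
\begin{equation}\label{avg}
\int_0^\infty e^{-\lambda r}w(p-r(1,\nu))\,dr\le C\lambda^{-1}w(p)\,.
\end{equation}
For $w_j$ this follows from (\ref{w3}) with $\beta=\half$. For $w_j'$ we apply the Cauchy-Schwarz inequality to the product of the two kernels, and then (\ref{w3}) with $\beta=\frac23$. Now (\ref{K}), (\ref{gam}) and (\ref{avg}) show that the finite quantity $X=\sup_Ke^{-\lambda t}|R_j|/w$ satisfies $X\le C+C\lambda^{-1}X$. For large $\lambda$ this gives (\ref{R}).

We regroup the curvature as
$$\Psi=\tilde H+\sum_j\tilde G_j\,,\qquad\tilde G_j=G_j-R_j\,,\qquad\tilde H=H+\sum_jR_j\,.$$
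Then $\tilde G_j$ is $\omega_j$-polarized and $|\tilde G_j|\le C\tilde m_j$, where $\tilde m_j=m_j+w_j$ is a function of $u_j$ with bounded integral over $[-T,T]$. Define
$$\N(t)=3+\sup_{K_t}|\tilde H|\,,\qquad\Gamma(t)=1+\sup_{\omega,l}\int_l|\alpha_\omega(\Psi)|\,dt\,,$$
where $l$ is any segment in $K_t$ with direction $L_\omega$. By (\ref{cross}),
\begin{equation}\label{GN}
\Gamma(t)\le C+\sup_{\omega,l}\int_l|\alpha_\omega(\tilde H)|\,dt\le C\N(t)\,.
\end{equation}
For $q\in K_t$ let $\Gamma_j(q)=1+\int_l|\alpha_j(\Psi)|\,dt$, where $l$ is the maximal segment in $K_t$ through $q$ with direction $L_j$. The field $\Box_A\tilde G_j=\Box_AG_j-S_j$ vanishes at $t=0$. So (\ref{t1}) and (\ref{t2}) give $|D_\perp G_j|\le Cm_j\Gamma_j$ and
\begin{equation}\label{boxG}
|\Box_A\tilde G_j|\le Cm_j\Gamma_j^2\quad\text{on }K_t\,.
\end{equation}
On each plane $N_{j,c}$ the function $\Gamma_j$ depends only on $y$. By (\ref{cross}) and the flux bound,
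\begin{equation}\label{Gj}
\int\Gamma_j^2\,dy\le C\,,\qquad\Gamma_j\le\Gamma(t)\,.
\end{equation}
Finally (\ref{wave}) becomes
\begin{equation}\label{boxH}
\Box_A\tilde H=i[\tilde H,\tilde H]+i\sum_j\big([\tilde G_j,\tilde H]+[\tilde H,\tilde G_j]\big)+i\sum_{j\ne k}[\tilde G_j,\tilde G_k]-\sum_j\Box_A\tilde G_j\,.
\end{equation}

\noindent{\bf Step 2: Estimate for $\N$.}
We apply (\ref{K}) to $\tilde H$, which has the same data as $H$. By (\ref{hyp}) and $\D H=-\sum_j\D G_j$ we have $|D_{t,x}\tilde H(0)|\le C\sum_jm_j$. So the data term is bounded by (\ref{c1}). By (\ref{n1}), (\ref{R}) and (\ref{boxG}) we have on the cone
$$|\Box_A\tilde H|\le C\Big(|\Pi_-^\nu H|+\sum_j\tilde m_j\Big)|\tilde H|+C\sum_{j\ne k}\tilde m_j\tilde m_k+C\,\Gamma(t)^2\sum_jm_j\,.$$
For the term with $\Pi^\nu_-H$ we use the Cauchy-Schwarz inequality and the flux through the cone. For the other terms we use (\ref{c1}), and for the last term in (\ref{K}) we use (\ref{gam}). Thus
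$$\N(t)\le C\,\Gamma(t)^2+C\Big(\int_0^t\N(s)^2ds\Big)^{\half}\,.$$
Since $\Gamma$ is nondecreasing, Gronwall's lemma gives
\begin{equation}\label{NG}
\N(t)\le C\,\Gamma(t)^2\,.
\end{equation}

\noindent{\bf Step 3: Estimate for $\Gamma$.}
Fix $t$ and a segment $p(s)=(s,x_*+s\omega)$ in $K_t$. We write $\N=\N(t)$, $\ell=\log\N$ and $\kappa_j=1-\omega\cdot\omega_j$. The constants will not depend on $\omega$.

We first bound the flux of $\tilde H$. By (\ref{n3}) and (\ref{R}),
$$|\Pi_-^\omega\tilde H|\le|\Pi^\omega_-H|+\sum_j\min\big(\N,C\kappa_j^{\half}w_j\big)\,.$$
Along a line with direction $L_\omega$ we have $du_j=-\kappa_jdt$. So $\kappa_j^{1/2}w_j$ is bounded in $L^{2,\infty}_t$ on this line, by (\ref{w1}). Now (\ref{w2}) implies
\begin{equation}\label{flux}
\int_{\{u_\omega=c\}\cap K_t}|\Pi^\omega_-\tilde H|^2dx\le C\ell\qquad\text{for all }\omega\text{ and }c\,.
\end{equation}

We apply (\ref{K}) to $\Phi=\alpha_\omega(\tilde H)$ at $p(s)$ and integrate over $s$. The data term and the terms $[\tilde G_j,\tilde G_k]$ contribute at most $C$, as in Step 2. For the other three terms in (\ref{boxH}) we use (\ref{c2}).

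{\em (a) The term $[\tilde H,\tilde H]$.} We have $|P_U|\le CU^2$. By (\ref{n2}) and (\ref{flux}), the contribution of $P_U$ is at most
$$\frac CU\int_{P_U}|\Pi_-^\omega\tilde H|^2\le C\min(\ell,\N^2U)\,.$$

{\em (b) The mixed terms.} We slice by the planes $N_{j,c}$. Since $\tilde m_j$ is integrable in $c$, a bound uniform in $c$ suffices. By (\ref{n4}) we may assume $\kappa_j>0$. On $N_{j,c}$ the function $v$ equals $x\cdot(\omega-\omega_j)$ up to a constant, so its derivative in the direction $\omega$ is $\kappa_j$. As $|z|^2\le2TU$ and $|x|<T$ on $P_U$, we obtain
\begin{equation}\label{vol}
|N_{j,c}\cap P_U|\le C\min(U^2\kappa_j^{-1},U)\le CU^{\frac32}\kappa_j^{-\half}\,.
\end{equation}
By (\ref{n4}) the contribution of $P_U$ is bounded by the supremum over $c$ of
$$\frac{C\kappa_j^{1/2}}U\int_{N_{j,c}\cap P_U}|\Pi_-^j\tilde H|\,dx\le C\min(\ell^{\half},\N U^{\half})\,.$$
For the first alternative we used the Cauchy-Schwarz inequality, (\ref{flux}) for the direction $\omega_j$, and the bound $CU^2\kappa_j^{-1}$ in (\ref{vol}). For the second we used the last bound in (\ref{vol}).

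{\em (c) The term $\Box_A\tilde G_j$.} It is $\omega_j$-polarized, so (\ref{n3}) gains the factor $\kappa_j$ in (\ref{boxG}). A generator of $N_{j,c}$ stays in $P_U$ for a time at most $U/\kappa_j$. By (\ref{Gj}), (\ref{GN}) and (\ref{vol}),
$$\frac{\kappa_j}U\int_{N_{j,c}\cap P_U}\Gamma_j^2\,dx\le C\min(1,\N^2U)\,.$$

There are at most $C\ell$ values $U\ge\N^{-4}$, and the remaining ones give a convergent geometric series. So (a), (b) and (c) together contribute at most $C\ell^2$.

{\em (d) The last term in (\ref{K}).} Let $h=\N$ where $v\le\N^{-2}$, and $h=|\Pi^\omega_-H|$ elsewhere. By (\ref{n3}) and (\ref{R}), and by (\ref{c2}) and $\E[H]\le C$,
$$|\alpha_\omega(\tilde H)|\le h+C\sum_j\kappa_jw_j\,,\qquad\iint h^2\,d\Sigma\,ds\le C\ell\,.$$
By (\ref{gam}) and (\ref{avg}), the term $\kappa_jw_j$ contributes at most $C\int\kappa_jw_j(p(s))\,ds\le C$. For $h$ we use that $\gamma\le r\,\Gamma(s)$ on the cone with vertex $p(s)$:
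\begin{align*}
\iint\frac{\gamma^2}{r^2}\,h\,d\Sigma\,ds&\le\Big(\iint\Gamma(s)^2\frac{\gamma^2}{r^2}\,d\Sigma\,ds\Big)^{\half}\Big(\iint h^2\,d\Sigma\,ds\Big)^{\half}\\
&\le C\Big(\ell\int_0^t\Gamma(s)^2ds\Big)^{\half}\,.
\end{align*}

In view of (\ref{GN}) we have shown
$$\Gamma(t)^2\le C\ell^4+C\ell\int_0^t\Gamma(s)^2ds\,.$$
By (\ref{NG}) we have $\ell\le C\log(2\Gamma(t))$, so that $C\ell^4\le\half\Gamma(t)^2+C'$. With $Y(t)=3+\int_0^t\Gamma^2ds$ we obtain $\Gamma^2\le CY\log(2\Gamma)$. This implies first $\Gamma\le CY$, and then $Y'\le CY\log Y$. Therefore $Y$, $\Gamma$ and $\N$ are bounded on $[0,T]$.

\noindent{\bf Step 4: Conclusion.}
We now know that $|H|\le C\sum_jw_j$ and $|H|\le C\sum_jw_j'$. The first bound shows that $\int|\Psi(t,x)|\,dt\le C$ on every vertical segment in $K$, hence $|A|\le C$. By (\ref{w1}) it also shows that $H(\cdot,x)$ is bounded in $L_t^{2,\infty}$. The second bound gives $\|H\|_{L^{5/2}(K)}\le C$, because $u_j$ and $u_{jk}$ are linearly independent. We use
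$$|H|^2\le\min(R,|H|)^2+R^{-\half}|H|^{\frac52}\qquad\text{with }R=\Big(2+\int|H|^{\frac52}dt\Big)^2\,.$$
By (\ref{w2}) this gives $\int|H|^2dt\le C\log(2+\int|H|^{5/2}dt)$ for each $x$, which implies the first part of (\ref{class}). The second part follows from $\Gamma\le C$ and (\ref{cross}).
\end{proof}

\section{Proof of Theorem \ref{Theorem1}}

Let $\eta_\epsilon\ge0$ be a radial mollifier supported in $|x|\le\epsilon\le1$. A subscript $\epsilon$ on the data denotes convolution with it. We put
$$m(u)=\epsilon^{-1}\mu([u-\epsilon,u+\epsilon])\ge1\,.$$
This function is bounded in $L^1_{loc}$ uniformly in $\epsilon$, and $(\mu_j)_\epsilon\le Cm_j$. Constants may now depend on the compact set under consideration, but not on $\epsilon$. We first restore the Gauss law.

\begin{lemma}\label{approx}
There are smooth $z^\epsilon$ with $|z^\epsilon|\le C$, $|\nabla z^\epsilon|\le C\sum_jm_j$ and $z^\epsilon\rightharpoonup0$, such that $(a_\epsilon,e_\epsilon+z^\epsilon)$ satisfies (\ref{Gauss}).
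\end{lemma}

\begin{proof}
Write $[a\cdot e]=[a_k,e_k]$. The defect $[a_\epsilon\cdot e_\epsilon]-[a\cdot e]_\epsilon$ in (\ref{Gauss}) is a sum of terms
$$\varrho=[a^{(k)}_\epsilon\cdot e^{(j)}_\epsilon]-[a^{(k)}\cdot e^{(j)}]_\epsilon\,.$$
For a test function $\phi$ we have $\eta_\epsilon*(\phi a_\epsilon^{(k)})\to\phi a^{(k)}$ boundedly at every point, by our convention at jumps. Hence $\varrho\rightharpoonup0$.

Let $j\ge1$ and $\xi\perp\omega_j$. Then $|\varrho|\le Cm_j$ and $|\partial_\xi\varrho|\le Cm_jm_k$, where the factor $m_k$ is absent if $\omega_k=\pm\omega_j$. Choose a vector $b$ with $b\cdot\omega_j=1$, and with $b\cdot\omega_k=0$ if $\omega_k\ne\pm\omega_j$. Choose $c$ with $\mu(\{c\})=0$. Using the potential $a_\epsilon$, solve
$$D_b\zeta=-\varrho\,,\qquad\zeta=0\ \text{ on }x\cdot\omega_j=c\,.$$
Adding $\zeta b$ to $e_\epsilon$ removes the term $\varrho$. Clearly $|\zeta|\le C$ and $|D_b\zeta|\le Cm_j$. Moreover
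$$D_bD_\xi\zeta=-D_\xi\varrho+[F_{b\xi},\zeta]\,,\qquad|F_{b\xi}|\le C\sum_lm_l\,.$$
Along a segment with direction $b$ each $m_l$ is either constant or has bounded integral. The function $m_j$ is of the second kind, and the factor $m_k$, if present, is of the first. Therefore $|D_\xi\zeta|\le C\sum_lm_l$.

Since $c$ is not an atom, $\varrho$ still tends weakly to zero after multiplication by the characteristic function of either side of the initial plane. Also $a_\epsilon\to a$ in $L^1_{loc}$. So every weak limit of $\zeta$ solves the homogeneous equation with zero initial value, and vanishes.

For $j=0$ we have $|\varrho|\le C$ and $|\nabla\varrho|\le C\sum_lm_l$. The same argument applies with $b=\omega_1$ and the plane $x\cdot\omega_1=0$.
\end{proof}

The bounds in this proof also hold for $\varrho=\dv e^{(j)}_\epsilon$ and $\varrho=[a_\epsilon^{(k)}\cdot e_\epsilon^{(j)}]$. Passing to a limit, we see that any $a^{(j)},e^{(j)}$ with (i) and (ii) of Definition \ref{Def1} can be completed by some $e^{(0)}$ to admissible data.

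\begin{proof}[Proof of existence]
Let $A^\epsilon$ be the smooth solution with data $(a_\epsilon,e_\epsilon+z^\epsilon)$ given by Proposition \ref{smooth}. Let $G_j^\epsilon$ be the parallel transport of $(G_j^0)_\epsilon$ along $L_j$, and $H^\epsilon=\Psi^\epsilon-\sum_jG_j^\epsilon$.

For every $T$ the bounds (\ref{hyp}) hold uniformly in $\epsilon$. The first three follow from Definition \ref{Def1} and Lemma \ref{approx}. The last one follows from the first identity in (\ref{t2}), because for $\xi\perp\omega_j$
$$|\partial_\xi a_\epsilon|+|\omega_j\cdot(e_\epsilon+z^\epsilon)|\le C\Big(1+{\sum_k}'m_k\Big)\,.$$

By Proposition \ref{main} and Step 4 of its proof, $A^\epsilon$ and its variation in $t$ are locally uniformly bounded, and $H^\epsilon$ is bounded in $L^2_{loc}$. Thus $\partial_tA^\epsilon$ and $\curl A^\epsilon$ are bounded in $L^1_{loc}$. So is $\dv A^\epsilon$, since $\partial_t\dv A^\epsilon=-[A^\epsilon\cdot E^\epsilon]$. Hence $\Delta_{t,x}A^\epsilon$ is a sum of first derivatives of functions bounded in $L^1_{loc}$, and $A^\epsilon$ is precompact in $L^1_{loc}$. We extend all fields by zero to $t<0$ and pass to a subsequence with
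$$A^\epsilon\to A\ \text{ in }L^p_{loc}\ (p<\infty)\,,\qquad H^\epsilon\rightharpoonup H\ \text{ in }L^2_{loc}\,.$$
The limit $A$ inherits both uniform bounds, and $A(0+,\cdot)=a$. The conditions (\ref{class}) define a closed convex set, so they hold for $H$. Also $[A^\epsilon,H^\epsilon]\rightharpoonup[A,H]$. It remains to show that
\begin{equation}\label{lim}
G_j^\epsilon\rightharpoonup G_j\,,\qquad[A^\epsilon,G_j^\epsilon]\rightharpoonup[A,G_j]\,,
\end{equation}
with $G_j$ given by (\ref{G}).

Fix $j$ and use the coordinates $(u,x)$, $u=u_j$. All norms are local. Put $V^\epsilon=\int_0^tE(G_j^\epsilon)\,dt'$. The measure
$$\partial_t(A^\epsilon-V^\epsilon)=\delta(t)a_\epsilon+E(H^\epsilon)+\sum_{k\ne j}E(G_k^\epsilon)$$
has mass $O(h^{1/2})$ on each slab $|u-c|\le h$. So $A^\epsilon-V^\epsilon$ is equicontinuous in $u$ with values in $L^1_x$. Since $\omega_j\cdot V^\epsilon=0$, it follows that $\omega_j\cdot A^\epsilon$ converges in $C_uL^1_x$. Hence the parallel transports converge to $W_j$ in $C_uL^1_x$.

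Let $\bar\eta_\epsilon$ be the one-dimensional marginal of $\eta_\epsilon$, and $\vartheta_\epsilon(u)=\int_u^\infty\bar\eta_\epsilon$. As $g_j^0$ is Lipschitz in $y$, we obtain
\begin{align*}
G_j^\epsilon&=\int\bar\eta_\epsilon(u-c)\,g_j(c,x)\,d\mu(c)+o(1)&&\text{in }L^1_{u,x}\,,\\
V^\epsilon&=\int\vartheta_\epsilon(u-c')\,E(g_j(c',x))\,d\mu(c')+o(1)&&\text{in }L^\infty_uL^1_x\,.
\end{align*}
This proves the first part of (\ref{lim}). It also shows that $V^\epsilon$ converges in $L^1_{u,x}$, so that $A^\epsilon-V^\epsilon$ converges in $C_uL^1_x$. Finally, $\int\bar\eta_\epsilon(u-c)\vartheta_\epsilon(u-c')\,du$ tends to $1$, $\half$ or $0$ according as $c<c'$, $c=c'$ or $c>c'$. Thus for every $c$ the function $\int\bar\eta_\epsilon(u-c)A^\epsilon(u,\cdot)\,du$ converges in $L^1_x$ to the mean of the two traces of $A$ on $N_{j,c}$. The second part of (\ref{lim}) follows by dominated convergence.
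\end{proof}

\begin{proof}[Proof of uniqueness and continuous dependence]
Let $A$ be any solution in the sense of Definition \ref{Def2}.

\noindent{\bf Step 1: The equation for $H$.}
Fix $j$, $c$ and a unit vector $\xi\perp\omega=\omega_j$. The restriction of $A$ to $N_{j,c}$ has the curvature component
$$f=\partial_\omega A_\xi-\partial_\xi A_\omega+[A_\omega,A_\xi]\,,$$
where $A_\xi=\xi\cdot A$. For almost every $x$ the component $A_\omega$ does not jump across $N_{j,c}$. Indeed $E(g_j)\perp\omega$, and the planes which carry atoms of the other waves meet $N_{j,c}$ in a null set. Consequently $f$ is the distributional limit, as $h\to0$, of the averages of $F_{L\xi}+\delta(t)a_\xi$ over $|u_j-c|<h$ at fixed $x$.

Let $\|f\|_{p,t}$ be the $L^p_y$-norm of the total variation of $f$ on the generators in $K_t$. This norm is lower semicontinuous under such limits. By (\ref{class}) and the proof of (\ref{cross}) we obtain $\|f\|_{\infty,T}\le C$ for every $T$. We claim that $W=W_j(c,\cdot)$ satisfies
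\begin{equation}\label{W}
\partial_\xi W+A_\xi W=WJ\,,\qquad J=\int_{-\infty}^tW^{-1}fW\,,
\end{equation}
where the integral is taken along the generator. For smooth potentials this follows by differentiating $W^{-1}(\partial_\xi W+A_\xi W)$ along the generator. In general we mollify the restricted potential. Its curvature then differs from the mollification of $f$ by a term which tends to zero in $L^1_{loc}$. The parallel transports converge in $L^1_yC_t$, and the mollifications of $f$ converge weakly$^*$ in the dual of this space. So (\ref{W}) survives in the limit.

It follows that for $t>0$
\begin{equation}\label{q}
q_{j,\xi}:=\partial_\xi g_j+[A_\xi,g_j]=W\big(\partial_\xi g_j^0+[J,g_j^0]\big)W^{-1}
\end{equation}
is locally bounded. We compute $\D G_j$ as in (\ref{t1}) and subtract it from the equation for $\Psi$. This gives
\begin{equation}\label{H}
(\partial_t+\sigma\cdot\nabla)H=\delta(t)H^0-\sigma_k[A_k,H]-\sum_{j,\xi}\int(\sigma\cdot\xi)\,q_{j,\xi}\,\delta(u_j-c)\,d\mu(c)\,.
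\end{equation}
The sources in the last sum lie in the range of $\Pi^j_-$. So Lemma \ref{energy} applies, and in particular $\E[H](T)\le C$.

\noindent{\bf Step 2: Differences.}
Let $A'$ be a second solution. We write $\check A=A-A'$, and similarly for other quantities. Put
\begin{gather*}
\varphi_t(x)=\sup_{t':\,(t',x)\in K_t}|\check A(t',x)|\,,\qquad X(t)=\|\varphi_t\|_{L^2}\,,\qquad Z(t)=\E[\check H](t)\,,\\
Y(t)=d^2+\int_0^t(X^2+Z^2)\,ds\,.
\end{gather*}
The equation for $W$ gives $|\check W|\le C\int|\check A|\,dt$ along each generator. Hence, with suprema taken over the generators in $K_t$,
\begin{equation}\label{dg}
\|\sup|\check W|\,\|_{L^2_y}\le CX(t)\,,\qquad\|\sup|\check g_j(c,\cdot)|\,\|_{L^2_y}\le CX(t)+C\|\check g_j^0(c,\cdot)\|_{L^2_y}\,.
\end{equation}
We integrate $\partial_t\check A=E(\check H)+\sum_jE(\check G_j)$ in time and obtain
\begin{equation}\label{X}
X(t)\le Cd+C\int_0^tZ\,ds+C\sum_j\int\|\check g_j\|_{L^2(N_{j,c}\cap K_t)}\,d\mu(c)\le CY(t)^{\half}\,.
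\end{equation}

For $k\ne j$, each generator of a plane $N_{j,c}$ meets a plane $N_{k,c'}$ in exactly one point. This defines an affine bijection between the generators of the two planes, whose linear part does not depend on $c,c'$. By (\ref{n3}), the variation of $\alpha_j(\check G_k)$ on a generator is at most the $\mu$-integral of $|\check g_k|$ over the crossing points. So (\ref{dg}), the flux bound for $\check H$ and lower semicontinuity give
$$\|\check f\|_{2,t}\le C\big(d+X(t)+Z(t)\big)\,.$$
We take differences in (\ref{q}), using this bound, (\ref{dg}) and $\|f\|_{\infty,T}+\|f'\|_{\infty,T}\le C$. The result is
$$\sum_j\int\|\check q_{j,\xi}\|_{L^2(N_{j,c}\cap K_t)}\,d\mu(c)\le CY(t)^{\half}\,.$$
Lemma \ref{energy}, applied to the difference of the equations (\ref{H}), now yields
$$Z(t)^2\le CY(t)+C\int\varphi_t(x)^2\,\rho(x)\,dx\,,\qquad\rho(x)=\int_0^{T-|x|}|H'|^2dt\,.$$
The function $\varphi_t$ is bounded, and $\rho$ is exponentially integrable by (\ref{class}). Splitting at $\rho=R$ we see that the last integral is at most $RX^2+Ce^{-R/C}$ for every $R>0$. We choose $R=C\log(2+X^{-2})$ and use (\ref{X}). This gives
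$$Y'=X^2+Z^2\le CY\log(2+Y^{-1})\,,\qquad Y(0)=d^2\,.$$
By Osgood's lemma $Y=0$ if $d=0$, and $Y\le Cd^{\,\theta'}$ for some $\theta'>0$ in general. The last inequality then bounds $X+Z$ by $Cd^{\,\theta}$. This proves uniqueness. The constants in (\ref{class}) are therefore those of Proposition \ref{main}, and the stated continuous dependence follows.
\end{proof}

By uniqueness the whole family $A^\epsilon$ converges. The solution is also independent of the way in which the data are decomposed in Definition \ref{Def1}. Indeed, after enlarging $\mu$ and the set of directions, the same approximations satisfy (\ref{hyp}) for any other decomposition.

\end{document}
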